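# A short spectral proof of the codimension-two waist inequality for Kazhdan manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader and Sauer proved that the finite covers of a closed Riemannian manifold with Kazhdan fundamental group satisfy a uniform waist inequality for real analytic maps to the plane. We give a short proof directly from the spectral gap that defines property (T). It applies to all continuous maps. The same argument shows that the finite covers of a Kazhdan 2-complex have the topological overlap property.

## 1. Introduction

Manifolds and covers are connected, covers carry the lifted metric, and $\mathcal H^m$ denotes Hausdorff measure.

**Theorem 1.** *Let $M$ be a closed Riemannian manifold of dimension $n\ge3$ whose fundamental group has property (T). There is $c>0$ such that for every finite cover $\bar M\to M$ and every continuous map $f:\bar M\to\mathbb R^2$, some $y\in\mathbb R^2$ satisfies*
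$$\mathcal H^{n-2}\big(f^{-1}(y)\big)\ge c\cdot\operatorname{vol}(\bar M).$$

### Previous results

For real analytic $f$, this is the Main Theorem of Bader and Sauer [BS]. Their proof has four stages.

1. Real coboundary expansion is derived from the $L^1$ fixed point theorem of [BGM], Kakutani's representation theorem and Banach ultrapowers.
2. Integral coboundary expansion follows from the Hoffman–Kruskal theorem.
3. Isoperimetric inequalities follow from Poincaré duality and Federer–Fleming deformation.
4. The waist inequality follows from Gromov's filling method [G1, G2], using a triangulation lemma for analytic maps.

Hofmann and Löh [HL] give another way to compare real and integral expansion constants in finite covers. It is formulated for sup-norms and concerns only the second stage. Frączyk and Lowe [FL] use minimal submanifolds to prove waist inequalities for generic piecewise linear maps on certain locally symmetric spaces, including in higher codimension. I know of no other proof for general Kazhdan groups.

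### What is new

The proof below uses none of the four stages. It involves no cohomology, filling inequality, triangulation or transversality. Besides basic measure theory and manifold topology, it needs two textbook facts: the GNS construction, and the continuity of the eigenline of an isolated simple eigenvalue.

The proof also removes the analyticity hypothesis, which [BS] suggested might be unnecessary. As in [BS], the constant is not explicit. We do not recover the isoperimetric inequalities of [BS], which are of independent interest. Sections 2–5 prove Theorem 1, and Section 6 gives the by-product on topological overlap.

### Outline and sources of ideas

Twist a random walk on the cover by the sign ambiguity of $\sqrt{f-y}$. For large $y$ the top eigenvalue is $1$, and its eigenvector changes sign when $y$ goes once around a large circle. Eigenvalues near $1$ turn out to be simple. So the top eigenvalue cannot stay near $1$ on the whole plane, and for some $y$ it lies in the gap that property (T) forbids. If the fibre over $y$ were small, the twisted walk would nearly come from a representation of the fundamental group, which is a contradiction.

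The sign-change principle is due to Herzberg and Longuet-Higgins [HLH]. It was applied to a moving half-integer magnetic flux in [A+, BP]. Lemma 4 is a form of Kato's inequality followed by one step of Moser iteration. Lemma 2 is the usual covering argument behind Eilenberg's inequality. The persistence of property (T) under approximate relations is a familiar idea; compare [Sh] and [Au, §6].

## 2. Setup

### The spectral gap

Fix $x_0\in M$ and let $\Gamma=\pi_1(M,x_0)$. A *based $k$-simplex* is a Lipschitz map $\Delta^k\to M$ sending all vertices to $x_0$. We call it a *loop* if $k=1$ and a *based triangle* if $k=2$. By Lipschitz approximation, every element of $\Gamma$ is the class $[\gamma]$ of a loop. Likewise, if $[\alpha][\beta]=[\gamma]$, there is a based triangle whose sides $01$, $12$, $02$ are $\alpha,\beta,\gamma$. Write $\gamma^-$ for the reverse of a path $\gamma$.

Fix a finite nonempty set $S$ of loops, closed under reversal, whose classes generate $\Gamma$. The symbol $\mathbb E$ always denotes a uniform average. For a unitary representation $U$ of $\Gamma$, the operator $U(S)=\mathbb E_{s\in S}\,U([s])$ is self-adjoint, and
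$$\|\xi\|^2-\langle U(S)\xi,\xi\rangle=\tfrac12\,\mathbb E_s\|U([s])\xi-\xi\|^2 .$$
Property (T) therefore says that there is $\kappa\in(0,1)$ such that, for every $U$,
$$\langle U(S)\xi,\xi\rangle\le(1-\kappa)\|\xi\|^2\quad\text{whenever $\xi$ is orthogonal to all invariant vectors.}\tag{T}$$
Put
$$\lambda_*=\sqrt{1-\kappa/4}\in(1-\kappa,1).$$
An eigenvector of $U(S)$ with eigenvalue different from $1$ is orthogonal to the invariant vectors. Hence **$\lambda_*$ is not an eigenvalue of any $U(S)$.**

### Random simplices

Let $p:\bar M\to M$ be a cover of degree $N$, and let $V=p^{-1}(x_0)$. For a based simplex $\sigma$ and $v\in V$, let $\sigma^v$ be the lift whose $0$-th vertex is $v$. For a loop $\gamma$, let $v\gamma$ be the endpoint of $\gamma^v$. This defines a transitive right action of $\Gamma$ on $V$.

We perturb these lifts at random. Once and for all, fix a smooth embedding $M\subset\mathbb R^D$, a tubular neighbourhood with projection $\rho$ onto $M$, and a closed ball $B\subset\mathbb R^D$ about $0$ such that $M+B$ lies in that neighbourhood. Let
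$$q:\bar M\times B\to\bar M$$
be the lift of $(x,a)\mapsto\rho(p(x)+a)$ with $q(x,0)=x$. It exists by homotopy lifting.

Given a continuous $f:\bar M\to\mathbb R^2$, put $\Phi=f\circ q$. For $v\in V$ and $a_0,\dots,a_k\in B$, define a simplex in the plane, in barycentric coordinates $t=(t_0,\dots,t_k)$, by
$$\sigma[v;a_0,\dots,a_k](t)=\Phi\Big(\sigma^v(t),\ \sum_i t_ia_i\Big).$$
In probabilities, $v,a_0,\dots,a_k$ are independent and uniform.

**Lemma 2.** *For each based $k$-simplex $\sigma$ with $k\in\{1,2\}$, there is $C_\sigma>0$, independent of $\bar M$, $f$ and $y$, such that*
$$\Pr\big(\sigma[v;a_0,\dots,a_k]\text{ hits }y\big)\le C_\sigma\,\mathcal H^{n-k}\big(f^{-1}(y)\big)/N .$$

*Proof.* Constants $C$ and $L$ depend only on $\sigma$ and the choices made on $M$. We must bound the probability that the random simplex $Z(t)=q(\sigma^v(t),\sum t_ia_i)$ meets $f^{-1}(y)$.

Fix $t$. Some $t_i$ is at least $1/3$. Conditioning on the other $a_j$ shows that $\sigma(t)+\sum t_ja_j$ has density at most $3^D/\operatorname{vol}(B)$. It lies in the compact set $M+B$. Since $\rho$ is a submersion, Fubini's theorem in finitely many charts shows that its image $p(Z(t))$ has density at most $C$ on $M$. Given all the $a_j$, the point $Z(t)$ is uniform among the $N$ preimages of $p(Z(t))$, by unique path lifting. So $Z(t)$ has density at most $C/N$ on $\bar M$.

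The map $Z$ is always $L$-Lipschitz. For small $r$, choose an $r$-dense set of at most $Cr^{-k}$ points in $\Delta^k$. If $Z$ meets a given ball of radius $r$, it sends one of these points into the concentric ball of radius $(L+1)r$, which has volume at most $Cr^n$. This has probability at most $Cr^{n-k}/N$. Sum over a covering of $f^{-1}(y)$ by small balls and take the infimum over such coverings. ∎

Put $w=\sup_y\mathcal H^{n-2}(f^{-1}(y))/N$. Since $\operatorname{vol}(\bar M)=N\operatorname{vol}(M)$, our task is to bound $w$ away from zero. We may assume $w<\infty$, so that every fibre is $\mathcal H^{n-1}$-null. Then for every $y$, every loop $\gamma$ and every based triangle $\sigma$,
$$\Pr\big(\gamma[v;a,b]\text{ hits }y\big)=0,\qquad \Pr\big(\sigma[v;a,b,b']\text{ hits }y\big)\le C_\sigma w.\tag{1}$$
From now on, all we use about $\Phi$ is its continuity and (1).

## 3. The twisted walk

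Identify $\mathbb R^2$ with $\mathbb C$. If a path $\eta:[0,1]\to\mathbb C$ misses $y$, choose a continuous $\zeta:[0,1]\to S^1$ with $\zeta^2=(\eta-y)/|\eta-y|$. Regarding $\zeta(0)$ and $\zeta(1)$ as column vectors in $\mathbb R^2$, define the real $2\times2$ matrix
$$\tau_y(\eta)=\zeta(0)\,\zeta(1)^{\mathsf T}.$$
The only other choice, $-\zeta$, gives the same matrix. If $\eta$ hits $y$, put $\tau_y(\eta)=0$. These matrices have the following properties.

* **(a)** $\|\tau_y(\eta)\|\le1$ and $\tau_y(\eta^-)=\tau_y(\eta)^{\mathsf T}$.
* **(b)** The range of $\tau_y(\eta)$ lies in $\mathbb R\sqrt{\eta(0)-y}$.
* **(c)** $\tau_y(\eta)$ is continuous in $(y,\eta)$, for the uniform topology, on the open set where $\eta$ misses $y$.
* **(d)** If $\eta_{01},\eta_{12},\eta_{02}$ are the sides of a continuous map $\Delta^2\to\mathbb C\setminus\{y\}$, then $\tau_y(\eta_{01})\tau_y(\eta_{12})=\tau_y(\eta_{02})$.

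The first three are immediate. For (d), choose one continuous square root on all of $\Delta^2$.

Give $V\times B$ its uniform probability measure. On the **real** Hilbert space $L^2(V\times B;\mathbb R^2)$ define, for each loop $\gamma$,
$$(T^y_\gamma\psi)(v,a)=\mathbb E_{b\in B}\ \tau_y\big(\gamma[v;a,b]\big)\,\psi(v\gamma,b),\qquad A_y=\mathbb E_{s\in S}\,T^y_s .$$
The reverse of $\gamma[v;a,b]$ is $\gamma^-[v\gamma;b,a]$. So (a) gives $\|T^y_\gamma\|\le1$ and $(T^y_\gamma)^*=T^y_{\gamma^-}$. In particular, $A_y$ is a self-adjoint contraction.

**Lemma 3.** *The operator $A_y$ is compact and norm-continuous in $y$. If $\sigma$ is a based triangle with sides $\alpha,\beta,\gamma$ as in Section 2, then*
$$\|T^y_\alpha T^y_\beta\psi-T^y_\gamma\psi\|_2\le2\,(C_\sigma w)^{1/4}\,\|\psi\|_4 .\tag{2}$$

*Proof.* Each $T^y_\gamma$ is an integral operator with kernel bounded by $N$, so it is Hilbert–Schmidt. If $y_j\to y$, the kernels converge almost everywhere, by (c) and the first part of (1). By dominated convergence, the operators converge in Hilbert–Schmidt norm.

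The sides of $\sigma[v;a,b,b']$ are $\alpha[v;a,b]$, $\beta[v\alpha;b,b']$ and $\gamma[v;a,b']$. Let $E$ be the event that this triangle hits $y$. Since $v\alpha\beta=v\gamma$, properties (a) and (d) give
$$\big|(T^y_\alpha T^y_\beta\psi-T^y_\gamma\psi)(v,a)\big|\le2\,\mathbb E_{b,b'}\big[\mathbf 1_E\,|\psi(v\gamma,b')|\big].$$
The point $(v\gamma,b')$ is uniform in $V\times B$. By the inequalities of Jensen and Hölder, the right side has $L^2$-norm at most $2\Pr(E)^{1/4}\|\psi\|_4$. Now apply (1). ∎

## 4. An eigenvalue in the gap

**Lemma 4.** *Suppose $A_y\psi=\lambda\psi$, with $\|\psi\|_2=1$ and $\lambda\ge\lambda_*$. Then $\|\psi\|_4^4\le4/3$, and $\lambda$ is a simple eigenvalue.*

*Proof.* Put $h=|\psi|^2$ and $u(v)=\mathbb E_b\,h(v,b)$, so that $\mathbb E u=1$. Let $U$ be the representation $(U(g)u)(v)=u(vg)$ on $L^2(V)$. Its invariant vectors are the constants. By (a) and Jensen's inequality,
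$$\lambda^2h(v,a)=|A_y\psi(v,a)|^2\le\mathbb E_{s,b}\,h(vs,b)=(U(S)u)(v).$$
In particular, $h$ is bounded. Multiply by $h$, average, and apply (T) to $u-1$:
$$\lambda^2\,\mathbb Eh^2\le\langle U(S)u,u\rangle\le1+(1-\kappa)(\mathbb Eu^2-1)\le\kappa+(1-\kappa)\,\mathbb Eh^2 .$$
Since $\lambda^2\ge1-\kappa/4$, we obtain $\mathbb Eh^2\le4/3$.

Now suppose $\psi_1,\psi_2$ are orthonormal $\lambda$-eigenvectors. Then $\psi_\pm=(\psi_1\pm\psi_2)/\sqrt2$ are also unit $\lambda$-eigenvectors. By (b), the vectors $\psi_1(v,a)$ and $\psi_2(v,a)$ both lie in $\mathbb R\sqrt{\Phi(v,a)-y}$ almost everywhere. We may therefore compute with them as with real numbers:
$$|\psi_1|^4+|\psi_2|^4+|\psi_+|^4+|\psi_-|^4=\tfrac32\big(|\psi_1|^2+|\psi_2|^2\big)^2 .$$
The left side has mean at most $16/3$. By Jensen's inequality, the right side has mean at least $\frac32\cdot2^2=6$. This is a contradiction. ∎

**Lemma 5.** *There is $y\in\mathbb C$ such that $\lambda_*$ is an eigenvalue of $A_y$.*

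*Proof.* Let $\lambda(y)\le1$ be the maximum of the spectrum of $A_y$. By Lemma 3 it is continuous in $y$, and it is an isolated eigenvalue whenever it is positive.

Take $R>\max|\Phi|$. For $0\le\theta\le2\pi$, put $y_\theta=-Re^{i\theta}$ and
$$\zeta_\theta=e^{i\theta/2}\exp\Big(\tfrac i2\operatorname{Arg}\big(1-\Phi/y_\theta\big)\Big),$$
where $\operatorname{Arg}$ is the principal argument. This is a continuous square root of $(\Phi-y_\theta)/|\Phi-y_\theta|$ on all of $\bar M\times B$. Hence
$$\tau_{y_\theta}\big(\gamma[v;a,b]\big)=\zeta_\theta(v,a)\,\zeta_\theta(v\gamma,b)^{\mathsf T}.$$
So the restriction of $\zeta_\theta$ to $V\times B$ is a unit vector fixed by $A_{y_\theta}$, and $\lambda(y_\theta)=1$. This vector is continuous in $\theta$, and $\zeta_{2\pi}=-\zeta_0$.

Suppose $\lambda(y)$ never equals $\lambda_*$. Then $\lambda(y)>\lambda_*$ everywhere by continuity, so $\lambda(y)$ is simple by Lemma 4. In a norm-continuous family of self-adjoint operators, the spectral projection of an isolated simple eigenvalue varies continuously [K, Ch. IV, §3]. Thus the two unit $\lambda(y)$-eigenvectors form a double cover of the $y$-plane. The path $\theta\mapsto\zeta_\theta$ is a non-closed lift of the closed path $\theta\mapsto y_\theta$. This is impossible, because the plane is simply connected. ∎

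## 5. Proof of Theorem 1

Suppose the theorem fails. Then there is a sequence of covers and maps with $w\to0$. For each term, Lemmas 5 and 4 provide $y$ and $\psi$ with
$$A_y\psi=\lambda_*\psi,\qquad\|\psi\|_2=1,\qquad\|\psi\|_4^4\le4/3 .$$
We suppress $y$ and the index of the sequence. All limits are taken along the sequence.

For each $g\in\Gamma$, fix a loop $\gamma_g$ representing it. Since $\Gamma$ is countable and $|\langle T_{\gamma_g}\psi,\psi\rangle|\le1$, we may pass to a subsequence along which
$$\varphi(g)=\lim\,\langle T_{\gamma_g}\psi,\psi\rangle$$
exists for every $g$. Given loops $\alpha,\beta$, apply (2) to a fixed based triangle with sides $\alpha,\beta,\gamma_{[\alpha][\beta]}$. This gives
$$\lim\,\langle T_\alpha T_\beta\psi,\psi\rangle=\varphi([\alpha][\beta]).$$
Three identities follow, for all $g,g'\in\Gamma$:
$$\varphi(g^{-1}g')=\lim\,\langle T_{\gamma_{g'}}\psi,T_{\gamma_g}\psi\rangle,\tag{3}$$
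$$\mathbb E_{s,s'}\,\varphi([s][s'])=\lim\,\langle A^2\psi,\psi\rangle=\lambda_*^2,\tag{4}$$
$$\mathbb E_s\,\varphi(g[s])=\lim\,\langle T_{\gamma_g}A\psi,\psi\rangle=\lambda_*\varphi(g).\tag{5}$$

By (3), every finite matrix $(\varphi(g_i^{-1}g_j))_{i,j}$ is a limit of Gram matrices, so $\varphi$ is a positive definite function. By (4), it is nonzero. The GNS construction [BHV, Theorem C.4.10] therefore gives a unitary representation $U$ of $\Gamma$ and a vector $\xi\ne0$ such that $\varphi(g)=\langle U(g)\xi,\xi\rangle$ and the vectors $U(g)\xi$ span a dense subspace. Identity (5) now reads
$$\big\langle U(S)\xi-\lambda_*\xi,\ U(g^{-1})\xi\big\rangle=0\qquad\text{for all }g\in\Gamma .$$
Hence $U(S)\xi=\lambda_*\xi$, which contradicts (T). ∎

## 6. A by-product: topological overlap

**Theorem 6.** *Let $X$ be a finite connected pure 2-dimensional simplicial complex whose fundamental group has property (T). There is $c>0$ such that for every finite cover $\bar X$ and every continuous $f:\bar X\to\mathbb R^2$, some point lies in the images of at least a fraction $c$ of the closed 2-simplices of $\bar X$.*

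*Proof.* Give $X$ and $\bar X$ the path metrics in which all 2-simplices are unit equilateral triangles. Let $N$ be the degree of the cover, and let $m$ be the largest number of 2-simplices whose images share a point. By compactness, there is $\delta>0$ such that every closed disc of radius $2\delta$ meets the images of at most $m$ of the 2-simplices.

Choose a Lipschitz map $f'$ with $|f'-f|\le\delta$. Let $B\subset\mathbb R^2$ be the closed disc of radius $\delta$ about $0$, and put $\Phi(x,a)=f'(x)+a$ on $\bar X\times B$. Define $S$, $V$ and $\sigma[v;a_0,\dots,a_k]$ as in Section 2. We check (1) with $w=m/N$.

For a fixed loop $\gamma$, the paths $\gamma[v;a,b]$ have a common Lipschitz constant, and their values at each time have uniformly bounded density in the plane. As in Lemma 2, such a path meets a given disc of radius $r$ with probability $O(r)$. So it hits $y$ with probability zero.

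If $\sigma[v;a,b,b']$ hits $y$, then $\sigma^v$ meets one of the at most $m$ two-simplices whose images come within $2\delta$ of $y$. Thus $v$ lies within a distance of that simplex which depends only on $\sigma$. Vertex degrees in $\bar X$ are bounded by those in $X$, so there are at most $C_\sigma m$ such $v$.

This proves (1). Sections 3–5 now apply verbatim and bound $m/N$ away from zero. ∎

Taking $\pi_1(X)=\mathrm{SL}_3(\mathbb Z)$ gives an infinite family of bounded-degree two-dimensional topological expanders. The existence of such families, asked for by Gromov [G2], was first proved by Kaufman, Kazhdan and Lubotzky [KKL] using Ramanujan complexes. Bader and Sauer remark that the overlap theorem could be formulated using integral coboundary expansion. I do not know a reference for Theorem 6, in which simplices are counted without multiplicity.

## References

[A+] Y. Aharonov, S. Coleman, A. S. Goldhaber, S. Nussinov, S. Popescu, B. Reznik, D. Rohrlich, L. Vaidman, *Aharonov–Bohm and Berry phases for a quantum cloud of charge*, Phys. Rev. Lett. 73 (1994); arXiv:hep-th/9312131.

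[Au] T. Austin, *The geometry of model spaces for probability-preserving actions of sofic groups*, arXiv:1512.01500.

[BGM] U. Bader, T. Gelander, N. Monod, *A fixed point theorem for $L^1$ spaces*, Invent. Math. 189 (2012), 143–148.

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[BP] M. V. Berry, S. Popescu, *Semifluxon degeneracy choreography in Aharonov–Bohm billiards*, J. Phys. A 43 (2010); arXiv:1001.2174.

[BS] U. Bader, R. Sauer, *Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group*, Geom. Funct. Anal. (2026), doi:10.1007/s00039-026-00748-y; arXiv:2407.19783.

[FL] M. Frączyk, B. Lowe, *Minimal submanifolds and waists of locally symmetric spaces*, arXiv:2609.40200.

[G1] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.

[G2] M. Gromov, *Singularities, expanders and topology of maps. Part 2*, Geom. Funct. Anal. 20 (2010), 416–526.

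[HL] F. Hofmann, C. Löh, *Quantitative chain extensions and integral cohomological fillings*, arXiv:2610.02987.

[HLH] G. Herzberg, H. C. Longuet-Higgins, *Intersection of potential energy surfaces in polyatomic molecules*, Discuss. Faraday Soc. 35 (1963), 77–82.

[K] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

[KKL] T. Kaufman, D. Kazhdan, A. Lubotzky, *Isoperimetric inequalities for Ramanujan complexes and topological expanders*, Geom. Funct. Anal. 26 (2016), 250–287.

[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000), 1–54.
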